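\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sh}{^{\sharp}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Rind}{Rind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\numberwithin{equation}{section}

\title[Support varieties and primitive ideals]
{On the support varieties of quantum Weyl modules at even and bad roots of unity}
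\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the support variety of every Weyl module over a small quantum group with the associated variety of a primitive ideal. The order of the root of unity may be even, divisible by a bad prime, or smaller than the Coxeter number.
\end{abstract}

\maketitle

\section{Introduction}

Support varieties turn homological questions about a finite-dimensional Hopf algebra into questions of geometry. For the first Frobenius kernel of a reductive group, the support varieties of Weyl modules were predicted by Jantzen. They were computed in \cite{NPV} in good characteristic and in \cite{UGA} in bad characteristic. For small quantum groups, to our knowledge, the same problem has been solved only under restrictions on the root of unity.

Let $\g$ be a simple complex Lie algebra with root system $\Delta$, Weyl group $W$, weight lattice $X$, Weyl vector $\rho$ and lacing number $\check r$. Let $U_\zeta$ be Lusztig's quantum group at a root of unity $\zeta\in\C$, and $u_\zeta\subset U_\zeta$ the small quantum group. We write $V(\lambda)$ and $L(\lambda)$ for the Weyl module and the simple module of highest weight $\lambda$. Let $q$ be the order of $\zeta^2$, and set $q_\alpha=q$ for a short root $\alpha$ and $q_\alpha=q/(q,\check r)$ for a long root. Throughout we assume that
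\[
q>\check r .
\]
The vectors $\alpha\sh=q_\alpha\alpha$ form a root system $\Delta\sh$. Its Lie algebra $\g\sh$ is $\g$ if $(q,\check r)=1$, and the Langlands dual of $\g$ otherwise. The support variety $\cV(M)$ of a finite-dimensional $U_\zeta$-module $M$ is the support of the Ext-algebra of $M$ over $u_\zeta$. It is a union of nilpotent orbits of $\g\sh$; see Section \ref{sec:supp}.

For odd $q$ larger than the Coxeter number, Ginzburg and Kumar \cite{GK} computed the cohomology of $u_\zeta$, and Ostrik \cite{Os} found $\cV(V(\lambda))$. Bendel, Nakano, Parshall and Pillen \cite{BNPP} extended Ostrik's theorem to small odd $q$ prime to the bad primes, and obtained partial results for the other odd orders. In these two theorems $\cV(V(\lambda))$ is the closure of a Richardson orbit. This cannot remain true when $q$ is even or divisible by a bad prime, however large $q$ is.

A similar difficulty occurs for admissible affine vertex algebras, whose associated varieties are closures of orbits $\OO_q$ that need not be special. Arakawa, van Ekeren and Moreau \cite{AvEM} described these orbits by primitive ideals with \emph{non-integral} central character. We show that their idea determines all the varieties $\cV(V(\lambda))$.

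Let $\rho\sh$ be the Weyl vector of $\g\sh$. For a weight $\mu$, let $J_\mu\subset U(\g\sh)$ be the annihilator of the simple $\g\sh$-module of highest weight $\mu$, and $\Var(J_\mu)\subset(\g\sh)^*\cong\g\sh$ its associated variety.

\begin{Th}\label{Th:main}
For every dominant weight $\lambda\in X$,
\[
\cV(V(\lambda))=\Var(J_{\lambda+\rho-\rho\sh}).
\]
This variety has dimension
$|\Delta|-\#\{\alpha\in\Delta\colon \langle\lambda+\rho,\alpha^\vee\rangle\in q_\alpha\Z\}$,
and it contains the support variety of every module in the block of $V(\lambda)$.
\end{Th}

When $(q,\check r)=1$, rescaling $\Delta\sh=q\Delta$ to $\Delta$ turns the ideal into $J_{(\lambda+\rho)/q-\rho}$. For instance, let $\g=E_8$, let $q$ be any even number, and take $\lambda=(q/2-1)\rho$. The support is then the closure of the non-special orbit $4A_1$.

The plan of the proof is that of \cite{AvEM}. We first show that the unknown variety lies in the irreducible variety $\Var(J_{\lambda+\rho-\rho\sh})$. We then count integral roots and use Joseph's dimension formula to see that the dimensions agree. Most of the work is in the first step, where primitive ideals make an induction over Levi subalgebras possible.

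For $\lambda=0$, the weight $\rho-\rho\sh$ is exactly the weight $\lambda_q$ of \cite[Theorem 1.1]{AvEM} for the Lie algebra $\g\sh$, in both cases of that theorem. We deduce the following, where $\pi_{\mathrm s}$ is the simple $\g\sh$-module whose highest weight is the highest short root.

\begin{Cor}\label{Cor:trivial}
The cohomology ring of $u_\zeta$ is a finite $\C[\g\sh]$-module with support
\[
\overline{\OO}_q=\begin{cases}
\{x\in\g\sh\colon(\ad x)^{2q}=0\}&\text{if }(q,\check r)=1,\\
\{x\in\g\sh\colon\pi_{\mathrm s}(x)^{2q/\check r}=0\}&\text{if }(q,\check r)\ne1.
\end{cases}
\]
\end{Cor}

For odd $q$ that is not a bad prime, this relation was observed in \cite{AvEM} by comparing tables with \cite{GK,BNPP}.

The method also applies to simple modules. The next result is due to Drupieski, Nakano and Parshall \cite{DNP} for odd $q$ larger than the Coxeter number.

\begin{Th}\label{Th:simple}
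If Lusztig's character formula holds for $L(\lambda)$, then
$\cV(L(\lambda))=\Var(J_{\lambda+\rho-\rho\sh})$.
\end{Th}

The character formula is known wherever the Kazhdan--Lusztig equivalence is available, see \cite[\S7]{Ta}. In type $A$, for example, this covers every $q$.

Several ingredients come from earlier work. Upper bounds by parabolic induction and lower bounds by the order of vanishing of a character are used in \cite{Os,NPV,BNPP}. The sign argument for simple modules follows \cite{DNP}. Finite generation of cohomology is known in great generality \cite{MPSW,AAPW}; we prove the equivariant form that we need using an obstruction class, in the spirit of \cite{BG}. The property established in Proposition \ref{Pro:borel} was raised in \cite{BKN} for large odd $q$.

Finally, we point out two limits of our results. We determine the support of the cohomology ring, but not the ring itself. We also leave aside the degenerate orders $q\le\check r$.

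\section{Support varieties}\label{sec:supp}

In this section we define support varieties and compare them for $U_\zeta$ and its parabolic subalgebras.

Let $Q\sh\subset X$ be the lattice spanned by $\Delta\sh$, and $G\sh$ the adjoint group of $\g\sh$, with maximal torus $T\sh$. Our Borel subalgebras correspond to the negative roots. We use the labels $G$, $B$, $P$, $L$ for $U_\zeta$ and its Borel, standard parabolic and standard Levi subalgebras, and $K$ for any of these. The corresponding subgroup of $G\sh$ is $K\sh$. The nilradicals of $\operatorname{Lie}B\sh$ and $\operatorname{Lie}P\sh$ are $\n\sh$ and $\fu\sh$, and $\fl\sh=\operatorname{Lie}L\sh$.

Let $\cC_K$ be the category of finite-dimensional $X$-graded modules over the subalgebra $K$ of $U_\zeta$. Let $\cC^1_K$ be the analogous category for the corresponding subalgebra of $u_\zeta$. Modules over $L$ are inflated to $P$ without comment. Everything in this section remains valid when $G$ is replaced by a standard Levi.

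We use the following standard facts. For arbitrary roots of unity see \cite[Chapters 33--36]{Lu}, \cite{AP,An,AG,Le,Ne}.

\smallskip
(A) The quantum Frobenius map gives exact central tensor functors $\operatorname{Rep}K\sh\to\cC_K$, compatible with restriction. They preserve weights, and we omit them from the notation. For even $q$ they include the usual twist by signs.

\smallskip
(B) For bounded complexes $M,N$ in $\cC^1_K$, set
\[
H_K(M,N)=\Ext^\bullet_{\cC^1_K}(M,N\otimes\C[T\sh])
=\bigoplus_{\nu\in Q\sh}\Ext^\bullet_{\cC^1_K}(M,N\otimes\C_\nu).
\]
The algebra $H_K=H_K(\C,\C)$ is graded commutative. It acts on $H_K(M,N)$ by tensoring on the right, and Yoneda products are bilinear for this action.

Induction from $\cC^1_K$ to the ind-completion of $\cC_K$ is exact and sends $\C[T\sh]$ to $\C[K\sh]$. (The parabolic case follows from the Levi case and the PBW basis.) Hence, for $M,N\in D^b(\cC_K)$,
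\[
H_K(M,N)=\Ext^\bullet_{\cC_K}(M,N\otimes\C[K\sh])
\]
is a rational $K\sh$-module. If $K$ is a Levi, its invariants are $\Ext^\bullet_{\cC_K}(M,N)$. The algebra $H_G$ is the cohomology ring of Corollary \ref{Cor:trivial}.

\smallskip
(C) For parabolics $P'\subset P$, derived induction $\Rind_{P'}^P\colon D^b(\cC_{P'})\to D^b(\cC_P)$ is right adjoint to restriction. It is transitive and satisfies the tensor identity and Kempf vanishing. Together with (B), this gives a Hochschild--Serre spectral sequence of $H_G$-modules
\begin{equation}\label{eq:ss}
R^i\ind_{P'{}\sh}^{P\sh}H^j_{P'}(M,N)\Longrightarrow H_P^{i+j}(M,\Rind_{P'}^PN).
\end{equation}

The strong linkage principle \cite{An} says the following. Let $\eta\in X$ be dominant and $w\in W$. Every composition factor of the cohomology of $\Rind_B^G\C_{w\eta-\rho}$ has the form $L(\eta'-\rho)$, with $\eta'\le\eta$ and $\eta'\in W\eta+Q\sh$. If $\eta$ is strictly dominant, then $L(\eta-\rho)$ occurs exactly once, in degree $\ell(w)$. There are no extensions between simple modules belonging to different classes $W\eta+Q\sh$.

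\smallskip
(D) The negative part $u^-$ of $u_\zeta$ has a PBW basis $\prod_{\alpha>0}F_\alpha^{a_\alpha}$, $0\le a_\alpha<q_\alpha$. For the De Concini--Kac filtration, the associated graded algebra is a skew polynomial ring modulo the elements $F_\alpha^{q_\alpha}$. This gives a multiplicative spectral sequence converging to $H^\bullet(u^-,\C)$, see \cite{GK,MPSW}. Its first page is a free module over a skew polynomial ring in classes $x_\alpha$ of degree $2$ and weight $\alpha\sh$. A basis consists of the square-free monomials in classes of degree $1$ and weights $\alpha>0$.

\smallskip
(E) Grade $X$ by a dominant coweight with centralizer $L$. The subalgebra $P$ then lies in degrees $\le0$, and its degree zero part is $L$. Let $N,N'$ be $L$-modules, each concentrated in one degree. Then $\Ext^\bullet_{\cC_P}(N,N')$ vanishes if $\deg N'>\deg N$, and equals $\Ext^\bullet_{\cC_L}(N,N')$ if the degrees agree. The same holds for $\cC^1$. In particular, the degree zero part of $H_P$ is inflated from $H_L$.

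\smallskip
Put $S=\C[\g\sh]$. We regard $\C[\fl\sh]$ as a subalgebra of $S$ by means of the $L\sh$-equivariant projection $\g\sh\to\fl\sh$.

\begin{Pro}\label{Pro:fg}
There is a class $\kappa\in\Ext^2_{\cC_G}(\C,\g\sh)=(H^2_G\otimes\g\sh)^{G\sh}$ with the following property. Through the resulting map $S\to H_G\to H_K$, the space $H_K(M,N)$ is a finitely generated $S$-module for all $M,N\in D^b(\cC_K)$. The action of $S$ factors through $\C[\n\sh]$ if $K=B$, and through $\C[\fl\sh]$ if $K=L$.
\end{Pro}

\begin{proof}
Since $q>\check r$, every nonzero element of $Q\sh$ is at least twice as long as a long root of $\Delta$. So $Q\sh$ contains no root and no sum of two distinct positive roots. By (D), $H^1_B=0$, and $H^2_B$ is a subquotient of the span of the $x_\alpha$. By \eqref{eq:ss} we get
\begin{equation}\label{eq:H2}
H^2_G=\ind_{B\sh}^{G\sh}H^2_B .
\end{equation}

Deform the quantum coordinate algebra flatly over $\C[\varepsilon]/(\varepsilon^2)$, replacing $\zeta$ by $\zeta(1+\varepsilon)$. Let $o_M\in\Ext^2_{\cC_G}(M,M)$ be the obstruction to lifting $M$. It is natural in $M$ and compatible with restriction to Levi subalgebras. Since we deform a bialgebra, it satisfies $o_{M\otimes N}=o_M\otimes1+1\otimes o_N$. The elements
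\[
o_E\in(H^2_G\otimes\End E)^{G\sh},\qquad E\in\operatorname{Rep}G\sh,
\]
therefore form a tensor derivation. By Tannakian duality they come from a single element $\kappa\in(H^2_G\otimes\g\sh)^{G\sh}$.

Let $L_i$ be the Levi attached to a simple root $\alpha_i$. We claim that $E=\g\sh$ does not lift over $L_i$. The generators $E_i,F_i$ would act by zero on any lift, because $\alpha_i\notin Q\sh$. The quantum integer $[\langle\mu,\alpha_i^\vee\rangle]_i$ would then vanish modulo $\varepsilon^2$ for every weight $\mu$ of $E$. This is false for $\mu=\alpha_i\sh$, since nonzero quantum integers have simple zeros. Hence $\kappa$ restricts nontrivially to $L_i$.

Now consider the $B\sh$-map $(\g\sh)^*\to H^2_B$ given by $\kappa$. For weight reasons it factors through $(\n\sh)^*$. By the last paragraph and \eqref{eq:H2} for $L_i$, it is nonzero on the weight $\alpha_i\sh$ for each $i$. These weight spaces span the socle of $(\n\sh)^*$, so $(\n\sh)^*\to H^2_B$ is injective.

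Thus every $x_\alpha$ is a permanent cycle and lifts to the image of $(\n\sh)^*$. By (D), $H^\bullet(u^-,\C)$ is finite over the subalgebra generated by these lifts. Filtering $M$ and $N$ by characters, we obtain the assertion for $B$.

For a parabolic $P$, apply \eqref{eq:ss} with $P'=B$, using $\Rind_B^PN=N$. Its second page is the direct image of a coherent sheaf along the proper map $P\sh\times^{B\sh}\n\sh\to\g\sh$, so it is finite over $S$. The same argument applies to a Levi $L$. In that case the coordinates of nonzero degree in the sense of (E) act by zero.
\end{proof}

For $M\in D^b(\cC_K)$ define
\[
\cV_K(M)=\supp_SH_K(M,M)\subset\g\sh,\qquad \cV(M)=\cV_G(M).
\]
This is a closed, conic, $K\sh$-stable subvariety. For odd $q$ prime to $\check r$, the usual Ext-groups over $u_\zeta$ are obtained by summing in (B) over $qX$ instead of $Q\sh$. This does not change the support, since the additional summands are modules over $H_G(M,M)$.

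The following properties are formal consequences of the Yoneda product and of long exact sequences. We have
\begin{equation}\label{eq:formal}
\begin{gathered}
\supp H_K(M,N)\subset\cV_K(M)\cap\cV_K(N),\\
\cV_K(M)=\bigcup_{N\text{ simple}}\supp H_K(M,N).
\end{gathered}
\end{equation}
The objects supported in a given closed set form a thick subcategory, which is stable under $E\otimes-$ for $E\in\cC_K$. Restriction to a smaller $K$ does not enlarge supports.

From \eqref{eq:ss} we obtain
\begin{equation}\label{eq:ind}
\cV_P(\Rind_{P'}^PN)\subset P\sh\cdot\cV_{P'}(N).
\end{equation}
In particular $\cV_P(M)=P\sh\cdot\cV_B(M)$ for $M\in\cC_P$. Thus $\cV(M)$ consists of nilpotent elements, and $\cV_P(M)\subset\fl\sh\oplus\fu\sh$. By (E), inflation $H_L(N,N)\to H_P(N,N)$ is $\C[\fl\sh]$-linear, so
\begin{equation}\label{eq:inf}
\cV_P(N)\subset\cV_L(N)+\fu\sh\qquad(N\in\cC_L).
\end{equation}

\begin{Pro}\label{Pro:borel}
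For $M\in\cC_G$ we have $\cV(M)\cap\n\sh=\cV_B(M)$.
\end{Pro}

\begin{proof}
Let $P$ be a minimal parabolic, with Levi $L$ and simple root $\alpha$. We first show that
\begin{equation}\label{eq:rankone}
\cV_P(M)\cap\fu\sh\subset\cV_B(M).
\end{equation}
Let $e\in\fu\sh\setminus\cV_B(M)$. A simple object of $\cC_P$ is inflated from $L$, and it restricts to a direct sum of simple objects $N_0$ of $\cC^1_L$. By \eqref{eq:formal}, it suffices to show that each localization $H_P(M,N_0)_e$ is zero.

Let $Z(\mu)\in\cC_P^1$ be the module of dimension $q_\alpha$ coinduced from $\C_\mu\in\cC^1_B$. Then $H_P(M,Z(\mu))=H_B(M,\C_\mu)$ vanishes at $e$. By the representation theory of $u_\zeta(\mathfrak{sl}_2)$, either $N_0$ is some $Z(\mu)$, and we are done, or there are exact sequences in $\cC^1_L$
\[
0\to N_0\to Z(\mu)\to N_1\to0,\qquad
0\to N_1\to Z(\mu')\to N_0\otimes\C_{-\alpha\sh}\to0 .
\]
The connecting maps for $H_P(M,-)$ are isomorphisms at $e$. So the Yoneda product $y\in H^2_L(N_0,N_0)$ of the two sequences acts bijectively on $H_P(M,N_0)_e$.

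On the other hand, $H_L(N_0,N_0)$ is a finite graded $\C[\fl\sh]$-module. Hence a power of $y$ lies in $\mathfrak mH_L(N_0,N_0)$, where $\mathfrak m\subset\C[\fl\sh]$ is the augmentation ideal. As $\mathfrak m$ vanishes at $e$, Nakayama's lemma gives $H_P(M,N_0)_e=0$. This proves \eqref{eq:rankone}.

Now let $e\in\cV(M)=G\sh\cdot\cV_B(M)$. The set
\[
Y=\{gB\sh\colon g^{-1}e\in\cV_B(M)\}
\]
is a nonempty subset of the Springer fibre of $e$. Suppose that $gB\sh\in Y$ and that the line $gP\sh/B\sh$ lies in the Springer fibre, for some minimal parabolic $P$. Then $g^{-1}e\in\cV_P(M)\cap\fu\sh$. This set is $P\sh$-stable, so \eqref{eq:rankone} shows that the whole line lies in $Y$. Any two points of a Springer fibre are joined by a chain of such lines \cite[Chapter 6]{Hu}. Hence $Y$ is the whole fibre, and the proposition follows.
\end{proof}

\section{Comparison with primitive ideals}\label{sec:incl}

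In this section we prove the inclusions $\subset$ in Theorems \ref{Th:main} and \ref{Th:simple}.

For $\xi\in X$, let
\[
\Delta(\xi)=\{\beta\in\Delta\sh\colon\langle\xi,\beta^\vee\rangle\in\Z\}
\]
be its integral root system. The coroot of $\alpha\sh$ is $\alpha^\vee/q_\alpha$, so $\alpha\sh\in\Delta(\xi)$ if and only if $\langle\xi,\alpha^\vee\rangle\in q_\alpha\Z$. The Weyl group of $\Delta(\xi)$ is the stabilizer of the coset $\xi+Q\sh$ in $W$.

Choose $\eta\in W\xi+Q\sh$ that is regular and pairs positively with its positive integral coroots. Then $J_{\eta-\rho\sh}$ is the unique maximal ideal with its central character. By the translation principle \cite{Ja}, its associated variety does not depend on the choice of $\eta$ in a given coset of $Q\sh$. It does not depend on the coset either, since each coset in $W\xi+Q\sh$ contains a $W$-conjugate of $\eta$ with the same positivity property.

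We denote this variety by $\overline\OO(\xi)$. It is the closure of one nilpotent orbit \cite{BB,Jo2}, and by \cite[Corollary 3.5]{Jo1}
\begin{equation}\label{eq:joseph}
\dim\overline\OO(\xi)=|\Delta|-|\Delta(\xi)|.
\end{equation}
For a standard Levi $L$, define $\overline\OO_L(\xi)\subset\fl\sh$ in the same way, using the class $W_L\xi+Q\sh$.

\begin{Lem}\label{Lem:orbits}
Let $P$ be a standard parabolic with Levi $L$.
\begin{enumerate}
\item If $\Delta(\xi)$ consists of roots of $\fl\sh$, then $G\sh\cdot(\overline\OO_L(\xi)+\fu\sh)=\overline\OO(\xi)$.
\item For all $w\in W$ we have $\overline\OO_L(w\xi)\subset\overline\OO(\xi)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take $\eta\in\xi+Q\sh$ strictly dominant. Let $\mathsf L$ and $\mathsf L'$ be the simple modules of highest weight $\eta-\rho\sh$ over $\g\sh$ and $\fl\sh$. The variety of the annihilator of a simple highest weight module is the closure of the saturation of the associated variety of the module \cite{BB}.

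The module $\mathsf L$ is a quotient of the module parabolically induced from $\mathsf L'$. This gives $\supset$ in (1). Both sides of (1) are irreducible. They have the same dimension by \eqref{eq:joseph}, since induction of orbits preserves codimension in the nilpotent cone. This proves (1).

Next, $\mathsf L'$ is the top weight space of $\mathsf L$ for the centre of $\fl\sh$. For the standard filtrations, $\operatorname{gr}\mathsf L'$ is therefore a quotient of $\operatorname{gr}\mathsf L$. This proves (2) for $w=1$. The general case follows because $\overline\OO(w\xi)=\overline\OO(\xi)$.
\end{proof}

The support varieties behave in a parallel way. Let $\cV_L[\xi]$ be the union of the $\cV_L(N)$, where $N$ runs over the simple $L$-modules whose highest weight $\mu$ satisfies $\mu+\rho\in W_L\xi+Q\sh$. This is a finite union of orbit closures. We write $\cV[\xi]=\cV_G[\xi]$.

\begin{Lem}\label{Lem:supports}
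Let $P$ be a standard parabolic with Levi $L$.
\begin{enumerate}
\item $\cV[\xi]\subset G\sh\cdot(\cV_L[\xi]+\fu\sh)$.
\item $\cV[\xi]\cap\fl\sh\subset\bigcup_{w\in W}\cV_L[w\xi]$.
\end{enumerate}
\end{Lem}

\begin{proof}
Every element of $W_L\xi+Q\sh$ has a $W_L$-conjugate in $\xi+Q\sh$. By strong linkage and induction on the highest weight, the following two families therefore generate the same triangulated subcategory of $D^b(\cC_P)$:
\begin{itemize}
\item the simple $L$-modules in the class $W_L\xi+Q\sh$;
\item the complexes $\Rind_B^P\C_\mu$ with $\mu+\rho\in\xi+Q\sh$.
\end{itemize}
Apply this to $G$ and to $P$. Since $\Rind_B^G=\Rind_P^G\Rind_B^P$, part (1) follows from \eqref{eq:ind} and \eqref{eq:inf}.

For (2), let $M\in\cC_G$ be simple in the class $W\xi+Q\sh$. If $\mu+\rho\notin W\xi+Q\sh$, linkage gives
\[
\Ext^\bullet_{\cC_B}(M,\C_{\mu+\nu})=\Ext^\bullet_{\cC_G}(M,\Rind_B^G\C_{\mu+\nu})=0
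\qquad(\nu\in Q\sh).
\]
Hence $H_B(M,\C_\mu)=0$ by (B), and $H_P(M,\Rind_B^P\C_\mu)=0$ by \eqref{eq:ss}. By the first paragraph, $H_P(M,N)=0$ for every simple $N$ whose class is not contained in $W\xi+Q\sh$. Now \eqref{eq:formal} and \eqref{eq:inf} give
\[
\cV_P(M)\subset\bigcup_{w\in W}(\cV_L[w\xi]+\fu\sh).
\]
An element of $\cV(M)\cap\fl\sh$ is $L\sh$-conjugate to an element of $\n\sh\cap\fl\sh$. The latter lies in $\cV_B(M)\subset\cV_P(M)$ by Proposition \ref{Pro:borel}. This proves (2).
\end{proof}

\begin{Pro}\label{Pro:incl}
We have $\cV[\xi]\subset\overline\OO(\xi)$ for all $\xi\in X$.
\end{Pro}

The proof occupies the rest of the section.

\subsection{Reduction to a numerical condition}
We prove the statement for all standard Levi subalgebras by induction on the semisimple rank $n$. We write $G$ for the Levi under consideration and disregard the centre of $\g\sh$. The case $n=0$ is trivial.

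By the induction hypothesis and parts (2) of Lemmas \ref{Lem:orbits} and \ref{Lem:supports},
\begin{equation}\label{eq:nondist}
\text{every non-distinguished orbit in $\cV[\xi]$ lies in $\overline\OO(\xi)$.}
\end{equation}

Suppose that $\Delta$ is reducible. The components of an element $e\in\cV[\xi]$ in the simple factors lie in the closure of the orbit of $e$, and they are not distinguished. Since $\overline\OO(\xi)$ is a product, \eqref{eq:nondist} gives $e\in\overline\OO(\xi)$. So we may assume that $\Delta$ is irreducible.

Suppose next that $\Delta(\xi)$ has rank less than $n$. After conjugating $\xi$ by $W$, it consists of roots of a proper standard Levi. Parts (1) of the two lemmas then give the result.

Suppose finally that $\Delta(\xi)$ has rank $n$. If $n=1$, the simple modules in question are Steinberg modules tensored with Frobenius pullbacks. They are projective over the small quantum group, so $\cV[\xi]=\{0\}$. Let $n\ge2$. By \eqref{eq:nondist}, it is enough to show that $\cV[\xi]$ contains no distinguished orbit.

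Assume the contrary, and let $\OO\subset\cV[\xi]$ be a distinguished orbit of minimal dimension. Let $\g\sh=\bigoplus\g_i$ be the Dynkin grading of $e\in\OO$. It is even, $\dim\g_0=\dim\g_2$, and $\dim\g_{\ge2}=\frac12\dim\OO$; see \cite{CM}. The orbit of $e$ under the group of $\g_0$ is open in $\g_2$. It is affine, since its stabilizer is finite, so its complement is a hypersurface. Hence $\g_{\ge2}\setminus\OO$ has dimension $\frac12\dim\OO-1$.

We now use Spaltenstein's formula \cite[Chapter 6]{Hu}, valid for every nilpotent orbit $\OO'$:
\begin{equation}\label{eq:half}
\dim(\OO'\cap\n\sh)=\tfrac12\dim\OO'.
\end{equation}
It shows that $\overline\OO$ contains an orbit $\OO'$ of codimension $2$. By minimality $\OO'$ is not distinguished, so $\OO'\subset\overline\OO(\xi)$. Put $d=|\Delta|-\dim\OO=\dim\g_0-n$. Then \eqref{eq:joseph} yields
\begin{equation}\label{eq:num}
|\Delta(\xi)|\le d+2 .
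\end{equation}
The coroots of $\Delta(\xi)$ form either the whole dual root system or the subsystem obtained by deleting one node from its extended Dynkin diagram. We show that this contradicts \eqref{eq:num}, with one exception.

\subsection{The classical types}
In type $A_n$ we have $\Delta(\xi)=\Delta\sh$ and $d=0$. In type $B_2$ we have $|\Delta(\xi)|\ge4$ and $d=0$. So \eqref{eq:num} fails in both cases.

In the other classical types, put $t=|\Delta_+|-n$, so that $t\ge6$. The marks of the extended diagram are at most $2$. Hence the coroots of $\Delta(\xi)$ are the roots of the fixed subalgebra of an inner automorphism of order at most $2$. Such a subalgebra has dimension at least $|\Delta_+|$, so $|\Delta(\xi)|\ge t$.

On the other hand $\g_4\ne0$, so $3\dim\g_0+2\le\dim\g\sh$, that is, $3d\le2t-2$. Now \eqref{eq:num} gives $3t\le2t+4$, a contradiction.

\subsection{The exceptional types}
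Table \ref{tab} lists the largest value of $d$, attained at the smallest distinguished orbit \cite{CM}, and the smallest value of $|\Delta(\xi)|$. In type $G_2$ the possible values of $|\Delta(\xi)|$ are $4$, $6$ and $12$. So \eqref{eq:num} fails unless $\Delta$ has type $G_2$ and $\Delta(\xi)$ has type $2A_1$.

\begin{table}[ht]
\begin{tabular}{|c|cc|cc|}
\hline
$\Delta$ & orbit & $d$ & subsystem & $|\Delta(\xi)|$\\
\hline
$G_2$ & $G_2(a_1)$ & $2$ & $2A_1$ & $4$\\
$F_4$ & $F_4(a_3)$ & $8$ & $2A_2$ & $12$\\
$E_6$ & $E_6(a_3)$ & $6$ & $3A_2$ & $18$\\
$E_7$ & $E_7(a_5)$ & $14$ & $2A_3+A_1$ & $26$\\
$E_8$ & $E_8(a_7)$ & $32$ & $A_5+A_2+A_1$ & $38$\\
\hline
\end{tabular}
\medskip
\caption{Data for the exceptional types}\label{tab}
\end{table}

\subsection{The remaining case in type $G_2$}
Here $W\xi+Q\sh=\frac12Q\sh\setminus Q\sh$. This class contains $\eta_0=\rho\sh/2$, and $\eta-\eta_0$ is dominant for every strictly dominant $\eta$ in the class. Let $M=L(\eta_0-\rho)$. By strong linkage,
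\begin{equation}\label{eq:bott}
\Rind_B^G\C_{w\eta_0-\rho}=M[-\ell(w)]\qquad(w\in W).
\end{equation}
The component of $V(\eta-\eta_0)\otimes M$ in our class contains $L(\eta-\rho)$ once, and its other composition factors are lower. By induction on $\eta$ we get $\cV[\xi]=\cV(M)$. As distinguished orbits have dimension at least $10$, it suffices to show that $\dim\cV(M)\le9$.

Let $\alpha$ and $\beta$ be the short and the long simple root of $\Delta\sh$, and let $\theta=2\alpha+\beta$. Let $P$ be the minimal parabolic attached to $\beta$. The variety $G\sh/P\sh$ is a quadric of dimension $5$. So its cotangent space $\fu\sh$ carries a nondegenerate $P\sh$-equivariant quadratic form $f\colon S^2\fu\sh\to\C_{-2\theta}$.

The weight $\eta_1=s_\alpha\eta_0$ satisfies $\langle\eta_1,\beta^\vee\rangle=1$ and $\langle\eta_1,\theta^\vee\rangle=2$. Thus $N=\ind_B^P\C_{\eta_1-\rho}$ is a Steinberg module of $L$, and it is projective in $\cC_L$ and $\cC^1_L$. Moreover $\eta_1-2\theta=s_\theta s_\alpha\eta_0$, and $\ell(s_\theta s_\alpha)=4$. Setting $N'=N\otimes\C_{-2\theta}$, we obtain from \eqref{eq:bott}
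\[
\Rind_P^GN=M[-1],\qquad\Rind_P^GN'=M[-4].
\]

By (E) and the projectivity of $N$, we have $\Ext^2_{\cC_P}(N,N\otimes\g\sh/\fu\sh)=0$. So $\mathrm{id}_N\otimes\kappa$ lifts to a morphism $N\to N\otimes\fu\sh[2]$. Applying this morphism twice and composing with $f$, we obtain
\[
\tilde f\colon N\to N'[4]\qquad\text{in }D^b(\cC_P).
\]
Its image in $H_P(N,N)$ is $f\cdot\mathrm{id}_N$. Since $\cV_P(N)\subset\fu\sh$ by \eqref{eq:inf}, the cone $C$ of $\tilde f$ has
\[
\cV_P(C)\subset\{x\in\fu\sh\colon f(x)=0\}.
\]

Now $\Rind_P^G\tilde f$ lies in $\Ext^1_{\cC_G}(M,M)$, which is zero. Hence $M$ is a direct summand of $\Rind_P^GC$. By \eqref{eq:ind}, $\dim\cV(M)\le5+4=9$. This completes the proof of Proposition \ref{Pro:incl}. \qed

\section{Proof of Theorems \ref{Th:main} and \ref{Th:simple}}

Put $\xi=\lambda+\rho$, so that $\Var(J_{\lambda+\rho-\rho\sh})=\overline\OO(\xi)$. By Proposition \ref{Pro:incl}, this variety contains the support of every module in the block of $V(\lambda)$. It is irreducible, and its dimension is given by \eqref{eq:joseph}. In view of Proposition \ref{Pro:borel} and \eqref{eq:half}, it remains to show that
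\begin{equation}\label{eq:goal}
\dim\cV_B(M)\ge\tfrac12\bigl(|\Delta|-|\Delta(\xi)|\bigr)
\end{equation}
for $M=V(\lambda)$, and for $M=L(\lambda)$ when Lusztig's formula holds.

Consider the affine Weyl group $W\ltimes Q\sh$. Let $A$ be the alcove in the antidominant chamber whose closure contains $0$, and let $\ell$ be the corresponding length function. Let $\xi_0$ be the point of $W\xi+Q\sh$ in $\overline A$. For strictly dominant $\eta$ in this class, let $y_\eta$ be the shortest element sending $\xi_0$ to $\eta$, and $\bar y_\eta\in W$ its linear part. Write
\[
\ch M=\sum_\eta a_\eta\ch V(\eta-\rho).
\]
In both of our cases,
\begin{equation}\label{eq:signs}
(-1)^{\ell(y_\xi)-\ell(y_\eta)}a_\eta\ge0\quad\text{for all }\eta,\qquad a_\xi=1 .
\end{equation}
This is trivial for $V(\lambda)$. For $L(\lambda)$, Lusztig's formula expresses these numbers as values at $1$ of parabolic Kazhdan--Lusztig polynomials, which have nonnegative coefficients \cite{KT}; see also \cite{DNP}.

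By (D), $\ch u^-=\prod_{\alpha>0}(1-e^{-\alpha\sh})/(1-e^{-\alpha})$. Taking characters in a minimal free resolution of $M$ over $u^-$ and using Weyl's formula, we find
\begin{equation}\label{eq:euler}
\sum_{i,\mu}(-1)^i\dim\Ext^i_{\cC^1_B}(M,\C_\mu)\,e^{\mu+\rho}
=\frac{\sum_\eta a_\eta\sum_{w\in W}\sgn(w)e^{w\eta}}{\prod_{\alpha>0}(1-e^{-\alpha\sh})}.
\end{equation}
Keep only the terms with exponent in $\xi_0+Q\sh$. The left side becomes the Euler characteristic of $H=H_B(M,\C_{\xi_0-\rho})$. Put $\Psi=\Delta(\xi_0)$, with Weyl group $W_\Psi$. The numerator on the right becomes
\[
\Sigma=\sum_\eta(-1)^{\ell(y_\eta)}a_\eta\sum_{v\in W_\Psi}\sgn(v)\,e^{v\bar y_\eta^{-1}\eta}.
\]

Call $\beta\in\Psi$ positive if the affine root $x\mapsto\langle x-\xi_0,\beta^\vee\rangle$ is positive on $A$. This defines a positive system $\Psi_+$. Since $y_\eta$ is shortest in its coset, it sends these affine roots to affine roots that are positive on $A$. Thus, for $\beta\in\Psi_+$, the function $x\mapsto\langle x-\eta,\bar y_\eta\beta^\vee\rangle$ is nonnegative at $0$. As $\eta$ is regular, we get
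\begin{equation}\label{eq:neg}
\langle\bar y_\eta^{-1}\eta,\beta^\vee\rangle<0\qquad(\beta\in\Psi_+).
\end{equation}

By Weyl's dimension formula for $\Psi$, the Taylor expansion of $\Sigma$ at $0$ has no terms of degree less than $|\Psi_+|$. Its term of degree $|\Psi_+|$ is a positive multiple of
\[
\Bigl(\sum_\eta(-1)^{\ell(y_\eta)}a_\eta\prod_{\beta\in\Psi_+}\langle\bar y_\eta^{-1}\eta,\beta^\vee\rangle\Bigr)\prod_{\beta\in\Psi_+}\beta .
\]
By \eqref{eq:signs} and \eqref{eq:neg}, the nonzero summands all have the same sign, and there is at least one of them. So this term is nonzero.

Finally, grade $H$ by height in $Q\sh$, that is, specialize $e^{\xi_0-\nu}$ to $z^{\operatorname{ht}\nu}$. We have shown that the Euler characteristic of $H$ has a pole of order $|\Delta_+|-|\Psi_+|$ at $z=1$. For $0<z<1$, its absolute value is at most the Hilbert series of $H$. By Proposition \ref{Pro:fg}, $H$ is a finite graded $\C[\n\sh]$-module, so its Hilbert series has a pole of order $\dim\supp H$ at $z=1$. Therefore
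\[
\dim\cV_B(M)\ge\dim\supp H\ge|\Delta_+|-|\Psi_+|.
\]
Since $|\Psi|=|\Delta(\xi)|$, this is \eqref{eq:goal}, and both theorems follow. \qed

\end{document}
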